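\documentclass[12pt, reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{thmI}{Theorem I}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\Bt}{\widetilde{B}}
\newcommand{\Vt}{\widetilde{V}}
\newcommand{\nr}{\textup{nr}}
\newcommand{\sm}{\textup{sm}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\newcommand{\defi}[1]{\textsf{#1}}
\numberwithin{equation}{section}

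\title{On the integral Hodge conjecture for intersections of four quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14C30, 14C25, 14J45, 14M10}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complete intersection of four quadrics in complex
projective $8$-space. We show that $X$ can carry an integral Hodge class of
degree four that is not algebraic, and that the fourfolds for which this
happens are dense in a nonempty Euclidean open subset of the parameter space.
In particular they are Zariski dense. The proof produces an unramified symbol
of degree three on a fourfold with $24$ nodes, and then smooths the nodes along
Hodge loci.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Outline of the main results}
Let $X$ be a smooth projective variety over $\C$, and let $Z^4(X)$ be the group
of Hodge classes in $\HH^4(X,\Z)$ modulo the classes of algebraic cycles. The
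\defi{integral Hodge conjecture} in degree four is the assertion that
$Z^4(X)=0$. This group is a stable birational invariant, and Voisin asked
whether it vanishes when $X$ is rationally connected
\cite[Question~16]{Voi07}. The answer is negative in general
\cite{CTV12,Sch19}, which leaves the problem of deciding the question in the
classical families of Fano manifolds, and of finding out how often it has a
negative answer within a given family.

We consider fourfolds that are smooth complete intersections of quadrics. Such
a fourfold is Fano when the number of quadrics is at most four. With one or two
quadrics it is rational, and with three it is birational to a quadric surface
bundle over $\PP^2$ \cite{Bea77}. In these cases $Z^4(X)=0$
\cite[\S8]{CTV12}. The following theorem treats the remaining case.

\begin{thmI}
Let $\calA$ be the complex vector space of quadruples of quadratic forms in
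nine variables, and for $b\in\calA$ let $V_b\subseteq\PP^8$ be the common zero
scheme. Let $\calN\subseteq\calA$ be the set of those $b$ for which $V_b$ is a
smooth fourfold and $Z^4(V_b)$ contains an element of order $2$. Then the
closure of $\calN$ in the Euclidean topology has nonempty interior. In
particular, $\calN$ is Zariski dense in $\calA$.
\end{thmI}

On a very general $V_b$ the only integral Hodge classes of degree four are the
multiples of the square of the hyperplane class, so that $Z^4(V_b)=0$. Thus
there is an open subset of $\calA$ in which the integral Hodge conjecture holds
on a dense set and fails on another dense set, and no finite union of proper
Hodge loci contains all the counterexamples. By Theorem~\ref{thm:CTV} below,
the smooth fourfolds $V_b$ with $b\in\calN$ also satisfy
$\HH^3_\nr(V_b,\Z/2)\ne0$.

\subsection{Discussion}
The first counterexamples to the integral Hodge conjecture were the torsion
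classes of Atiyah and Hirzebruch \cite{AH62}. Koll\'ar \cite{Kol92} found
counterexamples of infinite order, namely curve classes on very general
hypersurfaces of large degree in $\PP^4$. Neither source of examples is
available here. The cohomology of a smooth complete intersection has no
torsion, and curve classes on a Fano fourfold are algebraic by a theorem of
H\"oring and Voisin \cite{HV11}, recently extended to all rationally connected
varieties in \cite{HW26}. In degree four the conjecture holds for cubic
fourfolds \cite{Voi07} and for Gushel--Mukai fourfolds \cite{Per22}.

Colliot-Th\'el\`ene and Voisin \cite{CTV12} expressed $Z^4$ in terms of
unramified cohomology, and deduced that it is nonzero for the unirational
sixfolds of Colliot-Th\'el\`ene and Ojanguren \cite{CTO89}. Schreieder
\cite{Sch19} obtained unirational examples of dimension four. The first half of
our argument belongs to this line of work. As in \cite{HPT18,Sch19}, we take a
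symbol whose entries are ratios of coordinates and arrange that its residues
are split by Pfister relations. The idea of proving that such a symbol survives
by degenerating to a variety with a section is Schreieder's. The residues along
the exceptional divisors are handled with the Bloch--Ogus complex, as Creutz
and Viray do for Brauer classes on double covers in \cite[\S3.2]{CV15}.

This gives a class on a \emph{singular} intersection of four quadrics $V$.
That would suffice for an application to stable rationality, but it does not
suffice here, because the class need not remain a Hodge class on any smoothing
of $V$. We get around this by adding algebraic classes to it. Our $V$ is a
$(\Z/2)^4$-cover of $\PP^4$, and its intermediate covers supply many such
classes. Together with the vanishing cycles they give enough freedom to make
the Hodge loci through $V$ leave the discriminant and sweep out a dense subset
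of an open set. The last step is a variant of Green's density criterion for
Noether--Lefschetz loci (see \cite[\S5]{CHM88} and \cite[\S5.3.4]{Voi03}), in
which all of the loci are required to pass through a single point. Nodal
varieties were used to verify Green's criterion by Voisin \cite{Voi06}.

We do not prove that $\calN$ is dense in all of $\calA$, and the proof does not
yield the equations of a particular smooth counterexample.

\subsection{Outline}
The facts that we need about unramified cohomology and periods are collected in
\S\ref{sec:Notation}. In \S\ref{sec:Residues} we construct the nodal fourfold
$V$ and a non-algebraic homology class on it. In \S\ref{sec:Candidates} we lift
this class to the nearby smooth fibers and study the periods of the lifts.
Their first derivatives are computed in \S\ref{sec:Differential}, and
Theorem~I is deduced in \S\ref{sec:Density}.

\section{Notation and Background}\label{sec:Notation}

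All varieties are defined over $\C$. If $X$ is projective, possibly singular,
a class in $\HH_4(X,\Z)$ is \defi{algebraic} if it is an integral combination
of classes of surfaces in $X$. On a smooth projective fourfold we identify
$\HH_4$ with $\HH^4$. The smooth locus of $X$ is denoted $X^\sm$.

\subsection{Unramified cohomology}
For a field $K\supseteq\C$ and $a_1,\dots,a_n\in K^\times$, we write
$(a_1,\dots,a_n)\in\HH^n(K,\Z/2)$ for the cup product of the Kummer classes. As
$-1$ is a square, this symbol is alternating. The symbol $(a,b)$ vanishes if
and only if the form $\langle1,a,b,ab\rangle$ is isotropic. For a smooth
projective variety $X$, the residue maps form a complex \cite{BO74}
\begin{equation}\label{eq:BO}
\HH^3(\C(X),\Z/2)\longrightarrow\bigoplus_{x\in X^{(1)}}\HH^2(\C(x),\Z/2)
\longrightarrow\bigoplus_{x\in X^{(2)}}\HH^1(\C(x),\Z/2),
\end{equation}
and $\HH^3_\nr(X,\Z/2)$ is the kernel of the first map.

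\begin{theorem}[{\cite[Th\'eor\`emes 3.7 and 3.9]{CTV12}}]\label{thm:CTV}
Let $X$ be smooth, projective and rationally connected. Then $Z^4(X)$ is
finite, and its $2$-torsion subgroup is isomorphic to $\HH^3_\nr(X,\Z/2)$.
\end{theorem}

\subsection{Periods of intersections of quadrics}\label{subsec:Periods}
Let $Y\subset\PP^{c+4}$ be a fourfold cut out by $c$ quadratic forms $Q_i$.
Introduce a variable $\lambda_i$ for each $Q_i$, and bigrade polynomials by
their degrees in the $\lambda_i$ and in the coordinates of $\PP^{c+4}$. Let
$\Omega$ be the standard generator of
$\HH^0(\PP^{c+4},\Omega^{c+4}(c+5))$. For $\gamma\in\HH_4(Y^\sm,\C)$ and a
monomial $P=\lambda^a g$ of bidegree $(q,\,2q+c-5)$, set
\[
\langle\gamma,P\rangle:=\frac{(-1)^q\prod_i a_i!}{(2\pi\sqrt{-1})^c}
\int_{\tau(\gamma)}\frac{g\,\Omega}{\prod_iQ_i^{a_i+1}},
\]
where $\tau(\gamma)$ is the tube over $\gamma$, with fiber $(S^1)^c$, in the
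complement of the quadrics. We extend this linearly in $P$. A perturbation
$Q_i+tu_i$ of the equations is recorded by the polynomial
$u=\sum\lambda_iu_i$. For small $t$ the same tube may be used, so
\begin{equation}\label{eq:derivative}
\frac{d}{dt}\Big|_{t=0}\langle\gamma,P\rangle=\langle\gamma,uP\rangle .
\end{equation}
The \defi{Jacobian ring} of $Y$ is the quotient of the polynomial ring by the
$Q_i$ and the partial derivatives of $\sum\lambda_iQ_i$ with respect to the
coordinates of $\PP^{c+4}$. The following is the extension to complete
intersections of Griffiths' description of the cohomology of a hypersurface.

\begin{theorem}[\cite{Ter90,Kon91,Dim95}]\label{thm:Jacobian}
Suppose that $Y$ is smooth. Then $P\mapsto\langle\,\cdot\,,P\rangle$ maps the
polynomials of bidegree $(q,\,2q+c-5)$ into the step $F^{4-q}$ of the Hodge
filtration on $\HH^4(Y,\C)_{\textup{prim}}$, and it induces an isomorphism from
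the part of the Jacobian ring of this bidegree onto $F^{4-q}/F^{5-q}$.
\end{theorem}

We use this for $(c,q)=(4,1)$, $(2,2)$ and $(1,2)$. In each of these cases
$F^{5-q}=0$.

\section{Residues on a nodal fourfold}\label{sec:Residues}

Let $U=\C^5$ with coordinates $x_0,x_1,x_2,x_3,y$, and let $z_0,\dots,z_3$ be
four more coordinates. For $i=0,\dots,3$ put
\[
f_i:=x_iy+T_ix_i^2+\sum_{0\le a<b\le3}c_{i,ab}\,x_ax_b,
\qquad Q_i:=z_i^2-f_i,
\]
where the $28$ complex numbers $T_i$ and $c_{i,ab}$ are algebraically
independent over $\Q$. We set $c_{i,ba}:=c_{i,ab}$. Each $f_i$ is a
nondegenerate form on $U$, being the sum of a hyperbolic plane and a ternary
form with zero diagonal and nonzero off-diagonal entries.

Let $V\subset\PP^8$ be defined by $Q_0=\dots=Q_3=0$. It is a
$(\Z/2)^4$-cover of $\PP^4=\PP(U)$, with group generated by the involutions
$\sigma_i\colon z_i\mapsto-z_i$. For $I\subseteq\{0,1,2,3\}$, with complement
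$I^c$, let $V_I\subset\PP^{4+|I|}$ be defined by the $Q_i$ with $i\in I$, and
let $\pi_I\colon V\to V_I$ be the quotient by the $\sigma_k$ with $k\in I^c$.
This section is devoted to the following statement.

\begin{theorem}\label{thm:nodal}
There is a class in $\HH_4(V,\Z)$ that is not algebraic, but whose double is
algebraic.
\end{theorem}

\subsection{The singular points}
For $a\in\{0,1,2,3\}$ let $M_a$ be the $3\times3$ matrix
$(c_{i,ab})_{i,b\ne a}$. Its entries are algebraically independent, so its
eigenvalues are distinct and its left eigenvectors have no zero entry. Let
$e_0,\dots,e_3,o$ be the basis of $U$ dual to $x_0,\dots,x_3,y$, and put
\[
\calP_a:=\{e_a+to:\det(t+M_a)=0\},\qquad \calP:=\calP_0\cup\dots\cup\calP_3.
\]
For $p=e_a+to\in\calP_a$ we fix a nonzero row vector $(m_i(p))_{i\ne a}$ in
the left kernel of $t+M_a$, and we set $m_a(p):=0$. Since
$f_a(p)=t+T_a\ne0$, there are two points $p^+,p^-$ of $V$ above $p$. They have
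$z_a=\pm\sqrt{f_a(p)}$ and $z_i=0$ for $i\ne a$.

\begin{lemma}\label{lem:nodes}
The singular locus of $V$ consists of the $24$ points $p^\pm$ with
$p\in\calP$, and these are ordinary double points. If $|I|\le2$, then $V_I$ is
smooth.
\end{lemma}

\begin{proof}
A point $(p,z)$ of $V_I$ is singular if and only if there is a nonzero
$m\in\C^I$ such that
\begin{equation}\label{eq:singular}
m_if_i(p)=0\ \text{ for all }i,\qquad \sum m_i\,df_i(p)=0.
\end{equation}
Let $C_a\subset\PP^4$ be the line through $e_a$ and $o$. The quadric $f_i$ is a
general member of the linear system spanned by its monomials, whose base locus
is $\bigcup_{a\ne i}C_a$. By Bertini's theorem, \eqref{eq:singular} has no
solution with $p$ outside the four lines. There is none with $p=o$, where
$df_i=dx_i$. Let $p=e_a+to$. For $i\ne a$ we have
\[
f_i(p)=0,\qquad df_i(p)=\sum_{b\ne a}(t+M_a)_{ib}\,dx_b,
\]
whereas $df_a(p)$ involves $dy$. So \eqref{eq:singular} holds exactly when
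$p\in\calP_a$ and $m$ is proportional to $m(p)$. As $m(p)$ has three nonzero
entries, $V_I$ is smooth for $|I|\le2$, and the singular points of $V$ are the
$p^\pm$.

At $p^\pm$ the differentials $dQ_i$ span a space of dimension $3$. Near this
point $V$ is therefore the hypersurface $\sum m_i(p)Q_i=0$ in a smooth
fivefold. Work in the chart $x_a=1$, and let $(n_b)_{b\ne a}$ span the right
kernel of $t+M_a$. The tangent space of the fivefold has coordinates $y-t$, the
$z_b$ with $b\neq a$, and $\xi$, where $x_b=n_b\xi$ for $b\ne a$. The quadratic
part of the equation is
\[
\sum_{b\ne a}m_b(p)z_b^2-\Big(\sum_{b\ne a}m_b(p)n_b\Big)\xi(y-t)+c\,\xi^2
\]
for some $c\in\C$. The middle coefficient is nonzero because the eigenvalue is
simple. Hence this form is nondegenerate.
\end{proof}

It follows that $V$ is a normal Fano variety with terminal singularities. Let
$\Vt\to V$ be the blow-up of the nodes. Then $\Vt$ is smooth, its exceptional
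divisors are disjoint smooth quadric threefolds, and it is rationally connected
by \cite{Zha06}.

\subsection{An unramified symbol}
Consider the class
\[
\alpha:=\Big(\frac{x_1}{x_0},\frac{x_2}{x_0},\frac{x_3}{x_0}\Big)
\in\HH^3(\C(\PP^4),\Z/2).
\]
Since the symbol is alternating, $\alpha$ is unchanged by permutations of the
$x_i$.

\begin{prop}\label{prop:alpha}
The image of $\alpha$ in $\HH^3(\C(V),\Z/2)$ is a nonzero element of
$\HH^3_\nr(\Vt,\Z/2)$.
\end{prop}

\begin{proof}
Let $D$ be a prime divisor of $V$. Its image in $\PP^4$ is a divisor, and
$\alpha$ is unramified at $D$ unless this image is a hyperplane $x_i=0$. In
that case let $a,b,c$ be the other three indices. The residue at $D$ is a
multiple of $(x_b/x_a,\,x_c/x_a)$. On $D$ we have
\[
z_i^2=c_{i,ab}\,x_ax_b+c_{i,ac}\,x_ax_c+c_{i,bc}\,x_bx_c .
\]
Thus $\langle1,\,x_b/x_a,\,x_c/x_a,\,x_bx_c/x_a^2\rangle$ is isotropic over
$\C(D)$, and the residue is zero.

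So the only possible residues of $\alpha$ on $\Vt$ are at the exceptional
divisors. These are disjoint, so \eqref{eq:BO} shows that the residue at an
exceptional divisor $E$ is unramified on $E$. It therefore lies in
$\Br(E)[2]$, which is zero because $E$ is rational.

It remains to show that the image of $\alpha$ is nonzero. Set $x_0=1$, and let
\[
F:=\C(x_1,x_2,x_3,y),\qquad K:=\bigcup_{n\ge1}F((t^{1/n})).
\]
By algebraic independence, there is an embedding of $\C$ into the
algebraically closed field $\bigcup_n\C((t^{1/n}))$ that sends $T_i$ to
$T_i/t$ and fixes the $c_{i,ab}$. Extend it to an embedding
$\iota\colon F\to K$ fixing $x_1,x_2,x_3,y$. Then
\[
\iota(f_i)\in\frac{T_i}{t}\,x_i^2\,(1+tF),
\]
which is a square in $K$. Hence $\iota$ extends to
$\C(V)=F(\sqrt{f_0},\dots,\sqrt{f_3})$, and it sends $\alpha$ to
$(x_1,x_2,x_3)\in\HH^3(K,\Z/2)$. This symbol is nonzero over $F$, as one sees
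by taking three successive residues. It remains nonzero over $K$, because the
cohomology of $F$ injects into that of each $F((t^{1/n}))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nodal}]
By Theorem~\ref{thm:CTV} and Proposition~\ref{prop:alpha}, there is a
non-algebraic class $\widetilde\gamma\in\HH_4(\Vt,\Z)$ whose double is
algebraic. The kernel of $\HH_4(\Vt,\Z)\to\HH_4(V,\Z)$ comes from the
exceptional quadrics, so it consists of algebraic classes. Every algebraic
class on $V$ lifts to an algebraic class on $\Vt$, by taking strict transforms.
Hence the image of $\widetilde\gamma$ in $\HH_4(V,\Z)$ is not algebraic.
\end{proof}

\section{Candidate classes}\label{sec:Candidates}

We now lift the class of Theorem~\ref{thm:nodal} to the smooth fourfolds near
$V$. Proposition~\ref{prop:periods} gives equations for the locus on which a
lift is a Hodge class, and Proposition~\ref{prop:specialization} shows that a
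lift is not algebraic at a very general point of any connected family that
passes through $V$.

\subsection{The conditions imposed by the nodes}
Let $R$ be the part of bidegree $(1,1)$ of the Jacobian ring of $V$. It is the
space of sums $\sum\lambda_i\ell_i$, with $\ell_i$ linear, modulo the nine
independent relations
\[
\lambda_iz_i\quad(0\le i\le3),\qquad
\sum_i\lambda_i\,\partial_vf_i\quad(v=e_0,\dots,e_3,o).
\]
We have $R=R^+\oplus R^-$, where $R^+$ is spanned by the terms without a $z_j$
and $R^-$ has basis $\lambda_iz_j$ $(i\ne j)$. These spaces have dimensions
$15$ and $12$. Since the $f_i$ are nondegenerate, there is an isomorphism
\begin{equation}\label{eq:Rplus}
U^4/U\xrightarrow{\ \sim\ }R^+,\qquad
(v_0,\dots,v_3)\mapsto\sum\lambda_i\,\partial_{v_i}f_i,
\end{equation}
where $U$ is embedded diagonally. We regard $(R^+)^*$ and $(R^-)^*$ as
complementary subspaces of $R^*$. Let $N\subset R^+$ be the span of the four
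elements $\lambda_ix_i$. The only relation among them is
$\sum\lambda_ix_i=0$, so $\dim N=3$.

A node $\nu=p^\pm$ defines a functional
\[
\varphi_\nu\in R^*,\qquad
\varphi_\nu\Big(\sum\lambda_i\ell_i\Big):=\sum m_i(p)\,\ell_i(\nu).
\]
We can write $\varphi_{p^\pm}=\psi_p\pm\chi_p$ with $\psi_p\in(R^+)^*$ and
$\chi_p\in(R^-)^*$.

\begin{lemma}\label{lem:independent}
The twelve $\chi_p$ form a basis of $(R^-)^*$, and the twelve $\psi_p$ form a
basis of the annihilator of $N$ in $(R^+)^*$. Consequently, the $\varphi_\nu$
form a basis of the annihilator of $N$ in $R^*$.
\end{lemma}

\begin{proof}
For fixed $a$, the three vectors $m(p)$ with $p\in\calP_a$ are a basis of
$\{m\in\C^4:m_a=0\}$. For such $p$ we have
$\chi_p(\lambda_iz_a)=m_i(p)\sqrt{f_a(p)}$, and $\chi_p(\lambda_iz_j)=0$ if
$j\ne a$. This proves the first claim.

The coefficient of $y$ in $\partial_{e_b}f_i$ is $1$ if $b=i$ and $0$
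otherwise. So every element of $R^+$ has a representative
$\sum\lambda_i\ell_i$ in which no $\ell_i$ involves $y$. It is killed by the
$\psi_p$ with $p\in\calP_a$ if and only if $\ell_i(e_a)=0$ for all $i\ne a$.
This holds for all $a$ if and only if $\ell_i\in\C x_i$ for all $i$. Thus the
common kernel of the $\psi_p$ is $N$, which has codimension $12$.
\end{proof}

\subsection{The nearby fibers}
Let $B$ be a small neighborhood in $\calA$ of the point $(Q_0,\dots,Q_3)$,
which we take as origin, and let $\calV\to B$ be the universal family. By the
Morse lemma with parameters, near a node $\nu=p^\pm$ the family has an equation
\begin{equation}\label{eq:Morse}
\zeta_1^2+\dots+\zeta_5^2=\varepsilon_\nu(b),
\end{equation}
and $d\varepsilon_\nu(0)$ is a nonzero multiple of
$u\mapsto\sum m_i(p)u_i(\nu)$. These $24$ differentials are linearly
independent. To see this, evaluate them on $u=\ell\cdot\sum\lambda_i\ell_i$,
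where $\ell$ is a fixed linear form that vanishes at no node, and apply
Lemma~\ref{lem:independent}.

We may therefore take $B$ to be a polydisc in coordinates that include the
$\varepsilon_\nu$. Let $\Bt\to B$ be the polydisc obtained by replacing each
$\varepsilon_\nu$ with a coordinate $s_\nu$ satisfying
$s_\nu^2=\varepsilon_\nu$, and let $\Bt^\circ\subset\Bt$ be the open set on
which no $s_\nu$ vanishes. For $b\in\Bt^\circ$ the fiber $V_b$ is smooth. Its
monodromy is generated by the squares of the reflections in the vanishing
cycles $\delta_\nu$, so it is trivial. Thus the groups $\HH_4(V_b,\Z)$ are
identified with a single lattice $L$.

For $B$ small there is a retraction $\calV\to V$ that collapses the vanishing
spheres. Up to homotopy, $V$ is obtained from $V_b$ by attaching a $5$-cell
along each of them. Hence the induced map
\[
r\colon L\longrightarrow\HH_4(V,\Z)
\]
is surjective, with kernel generated by the $\delta_\nu$. Define
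\[
L_0:=\{\gamma\in L: r(\gamma)\text{ is algebraic}\}.
\]
By Theorem~\ref{thm:nodal} we can fix $\gamma_0\in L\setminus L_0$ with
$2\gamma_0\in L_0$. We call the elements of $\gamma_0+L_0$ the
\defi{candidate classes}.

In the space of polynomials of bidegree $(1,1)$, choose a complement to the
nine relations defining $R$, and identify it with $R$. If $B$ is small, it is
also a complement to the corresponding relations for every $V_b$. For
$\gamma\in L\otimes\C$ we obtain a holomorphic map
\[
\Pi_\gamma\colon\Bt^\circ\longrightarrow R^*,\qquad
\Pi_\gamma(b)(\omega):=\langle\gamma,\omega\rangle\ \text{ computed on }V_b .
\]

\begin{prop}\label{prop:periods}\hfill
\begin{enumerate}
\item A class $\gamma\in L$ is a Hodge class on $V_b$ if and only if
$\Pi_\gamma(b)=0$.
\item Each $\Pi_\gamma$ extends holomorphically to $\Bt$.
\item If $\gamma\in L_0\otimes\C$, then $\Pi_\gamma(0)=0$.
\end{enumerate}
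\end{prop}

\begin{lemma}\label{lem:vanishing}
We have $\Pi_{\delta_\nu}=s_\nu\Psi_\nu$, where $\Psi_\nu$ is holomorphic on
$B$ and $\Psi_\nu(0)=\kappa_\nu\varphi_\nu$ for some $\kappa_\nu\in\C^\times$.
\end{lemma}

\begin{proof}
Let $\nu=p^\pm$ with $p\in\calP_a$, and work in the chart $x_a=1$. Write
$Q_{i,b}$ for the equations of $V_b$, and enlarge the family to the level sets
$Q_{i,b}=t_i$ $(0\le i\le3)$. It still has a local equation \eqref{eq:Morse},
with right-hand side $\varepsilon(b,t)$, and the vector
$(\partial\varepsilon/\partial t_i)_i$ at the origin is a nonzero multiple of
$m(p)$. For a linear form $\ell$, let $J_\ell(b,t)$ be the integral of
$\ell\,\Omega/(dQ_{0,b}\wedge\dots\wedge dQ_{3,b})$ over the vanishing sphere.
Substitute $\zeta=\sqrt\varepsilon\,\zeta'$. The Taylor terms of odd order
integrate to zero, so
\[
J_\ell=\varepsilon^{3/2}h_\ell,\qquad h_\ell(0,0)=c\,\ell(\nu),
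\]
where $h_\ell$ is holomorphic and $c\ne0$ does not depend on $\ell$. By
Cauchy's formula,
$\langle\delta_\nu,\lambda_i\ell\rangle=-(\partial J_\ell/\partial t_i)(b,0)$.
This is $\varepsilon_\nu^{1/2}$ times a holomorphic function of $b$, whose
value at $0$ is a fixed nonzero multiple of $m_i(p)\ell(\nu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:periods}]
By Theorem~\ref{thm:Jacobian}, the classes
$\langle\,\cdot\,,\omega\rangle$ with $\omega\in R$ span
$F^3\HH^4(V_b,\C)$. This gives (1).

The $\delta_\nu$ are pairwise orthogonal and have square $2$, so $L\otimes\Q$
is the sum of their span and its orthogonal complement. A class orthogonal to
all $\delta_\nu$ is represented by a cycle outside the Milnor balls, that is,
by a cycle in $V^\sm$. Its periods are integrals over a fixed tube, so they are
holomorphic on $B$. With Lemma~\ref{lem:vanishing}, this gives (2).

For (3), restrict the family to a disc through $0$ whose other points lie in
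$\Bt^\circ$. As the monodromy is trivial, the limit Hodge filtration is the
limit of the Hodge filtrations of the fibers. Moreover, $r$ is a morphism from
the limit Hodge structure to the mixed Hodge structure on $\HH_4(V,\Q)$
\cite[Chapter~11]{PS08}. For $\omega\in R$, the functional
$\gamma\mapsto\Pi_\gamma(0)(\omega)$ is a limit of elements of $F^3$, so it
kills $F^{-2}(L\otimes\C)$. It also kills $\ker r$, by
Lemma~\ref{lem:vanishing}. If $\gamma\in L_0$, then
$r(\gamma)\in F^{-2}\HH_4(V,\C)$, and by strictness
$\gamma\in F^{-2}(L\otimes\C)+(\ker r)\otimes\C$. Hence $\Pi_\gamma(0)=0$.
\end{proof}

\subsection{Specialization of cycles}

\begin{prop}\label{prop:specialization}
Let $Z$ be a polydisc, and let $g\colon Z\to\Bt$ be a holomorphic map whose
image contains $0$ and meets $\Bt^\circ$. Let $\gamma$ be a candidate class
such that $\Pi_\gamma\circ g=0$. Then for all $z$ in a dense subset of $Z$, the
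fourfold $V_{g(z)}$ is smooth and $Z^4(V_{g(z)})$ contains an element of order
$2$.
\end{prop}

\begin{proof}
Pull back to $Z$ the relative Chow varieties of effective $2$-cycles of all
degrees. This gives countably many irreducible analytic spaces, each proper
over $Z$, so their images are closed analytic subsets of $Z$. Remove from $Z$
those images that are not all of $Z$, and remove $g^{-1}(\Bt\setminus\Bt^\circ)$.
What remains is dense, by Baire's theorem.

Let $z$ be a remaining point, and let $S\subset V_{g(z)}$ be a surface. Then
$S$ belongs to a connected family of cycles that surjects onto $Z$, and this
family has a member supported on $V$. The image of the cycle class under the
retraction $\calV\to V$ is constant in the family. So $r([S])$ is algebraic.
Thus every algebraic class on $V_{g(z)}$ lies in $L_0$, and no odd multiple of
$\gamma$ is algebraic. On the other hand, $\gamma$ is a Hodge class on
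$V_{g(z)}$ by Proposition~\ref{prop:periods}. Since $V_{g(z)}$ is a Fano
manifold, it is rationally connected, and $Z^4(V_{g(z)})$ is finite by
Theorem~\ref{thm:CTV}. The image of $\gamma$ in this group therefore has even
order.
\end{proof}

\section{The differential of the periods}\label{sec:Differential}

Let $T$ be the tangent space of $\Bt$ at $0$. We write its elements as pairs
$w=(s,u)$, where $s=(s_\nu)\in\C^{24}$ and $u$ is a tangent vector to $B$ that
is killed by all the $d\varepsilon_\nu$. Consider the bilinear map
\[
D\colon(L_0\otimes\R)\times T\longrightarrow R^*,\qquad
D(\gamma,w):=d\Pi_\gamma(0)(w),
\]
which is real linear in $\gamma$ and complex linear in $w$.

\begin{theorem}\label{thm:differential}
There exist $\gamma_1\in L_0\otimes\R$ and $w_1=(s,u)\in T$, with all
$s_\nu\ne0$, such that
\begin{enumerate}
\item $D(\gamma_1,w_1)=0$;
\item $D(\gamma_1,\,\cdot\,)\colon T\to R^*$ is surjective;
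\item $D(\,\cdot\,,w_1)\colon L_0\otimes\R\to R^*$ is surjective.
\end{enumerate}
\end{theorem}

We use two kinds of classes. The first are the vanishing cycles, for which
Lemma~\ref{lem:vanishing} gives
\begin{equation}\label{eq:Ddelta}
D(\delta_\nu,(s,u))=\kappa_\nu s_\nu\varphi_\nu .
\end{equation}
The second come from the quotients $V_I$ with $|I|=1$ or $2$.

\subsection{Classes from the intermediate covers}
For $|I|\in\{1,2\}$, let $H_I\subset\HH_4(V^\sm,\R)$ be the subspace on which
$\sigma_i$ acts by $-1$ for $i\in I$ and by $+1$ for $i\notin I$. The image
$\pi_I(V^\sm)$ is the complement of a finite set in the smooth fourfold $V_I$.
So $\pi_{I*}$ identifies $H_I$ with the subspace of $\HH_4(V_I,\R)$ on which
every $\sigma_i$ with $i\in I$ acts by $-1$. The fourfold $V_I$ is a quadric or
an intersection of two quadrics, so $\HH_4(V_I,\Q)$ is spanned by algebraic
classes \cite{Rei72}. Since $\pi_{I*}$ is injective on the invariant part of
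$\HH_4(V,\Q)$, that part is spanned by algebraic classes as well. Transport of
cycles to the nearby fibers therefore defines a map $H_I\to L_0\otimes\R$,
which we omit from the notation.

Let $I=\{i,j\}$. For $q\ge0$, let $R_I^{(q)}$ be the part of bidegree $(q,1)$
of the Jacobian ring of $V_I$ that is spanned by the terms without $z_i$ or
$z_j$. The sum of these spaces is the quotient of
$\C[\lambda_i,\lambda_j]\otimes U^*$ by the relations
$\lambda_i\partial_vf_i+\lambda_j\partial_vf_j$ with $v\in U$. As $f_i$ and
$f_j$ are nondegenerate, each $R_I^{(q)}$ has dimension $5$, and multiplication
by $\lambda_i$ and by $\lambda_j$ are isomorphisms
$R_I^{(q)}\to R_I^{(q+1)}$. Setting $\lambda_k=0$ for $k\notin I$ gives a map
\[
R^+\longrightarrow R_I^{(1)},\qquad\omega\mapsto\omega_I .
\]
In terms of \eqref{eq:Rplus}, this is the map $U^4/U\to U$ given by
$v_i-v_j$.

Each $\sigma_i$ acts on $\Omega$ by $-1$. So Theorem~\ref{thm:Jacobian} shows
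that for $|I|=2$ the period pairing on $V_I$ identifies $H_I\otimes\C$ with the
dual of $R_I^{(2)}$. In the same way, $H_{\{i\}}$ is a line, spanned by a class
$\eta_i$ with $\langle\pi_{\{i\}*}\eta_i,\lambda_i^2\rangle\ne0$.

Write $z_{I^c}:=\prod_{k\notin I}z_k$. We consider perturbations of the form
\begin{equation}\label{eq:u}
u=\sum_{|I|=2}\mu_I\,z_{I^c},\qquad
\mu_{\{i,j\}}=u_{ij}\lambda_i+u_{ji}\lambda_j,
\end{equation}
with $(u_{ij})_{i\ne j}\in\C^{12}$. Only one of the $z_k$ is nonzero at a node,
so such a $u$ is killed by all the $d\varepsilon_\nu$.

\begin{lemma}\label{lem:Deta}
Let $u$ be as in \eqref{eq:u} and let $w=(s,u)$. There are nonzero constants
$k_I$ and $k_i$, independent of $w$, for which the following hold.
\begin{enumerate}
\item If $|I|=2$ and $\eta\in H_I$, then $D(\eta,w)\in(R^+)^*$, and
\[
D(\eta,w)(\omega)=k_I\,\langle\pi_{I*}\eta,\ \mu_I\,\omega_I\rangle
\qquad(\omega\in R^+).
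\]
\item We have $D(\eta_i,w)\in(R^-)^*$. Its value on $\lambda_bz_j$ $(b\ne j)$
is $k_i\,u_{ij}$ if $b=i$, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|I|\in\{1,2\}$ and $\eta\in H_I$. The map $\Pi_\eta$ is pulled back from
$B$, so \eqref{eq:derivative} gives
$D(\eta,w)(\omega)=\langle\eta,u\omega\rangle$, computed on $V$. The
polynomial $u\omega$ has bidegree $(2,3)$. Comparing the actions of the
$\sigma_k$, we see that a monomial of $u\omega$ pairs to zero with $\eta$
unless it has the form $z_{I^c}P$, with $P$ free of the $z_k$. We claim that in
this case
\begin{equation}\label{eq:pushforward}
\langle\eta,z_{I^c}P\rangle=\pm2^{-|I^c|}\,
\langle\pi_{I*}\eta,\ P|_{\lambda_k=0\text{ for }k\notin I}\rangle,
\end{equation}
where the sign depends only on $I$.

Near $V$, the quotient of $\PP^8$ by the $\sigma_k$ with $k\notin I$ is a
neighborhood of $V_I$ in the total space of
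$\mathcal O(2)^{\oplus|I^c|}$ over $\PP^{4+|I|}$, with the $Q_k$ as fiber
coordinates. The quotient map takes the tube over $\eta$ to the tube over
$\pi_{I*}\eta$. Modulo differentials from $\PP^{4+|I|}$, we have
$z_k\,dz_k=\frac12dQ_k$. So the integrand on the left of
\eqref{eq:pushforward} is the pullback of a form on $\PP^{4+|I|}$ times
$\bigwedge_{k\notin I}dQ_k/(2Q_k^{a_k+1})$, where $a_k$ is the exponent of
$\lambda_k$ in $P$. Integrating over the circles around $Q_k=0$ gives zero if
some $a_k>0$, and gives \eqref{eq:pushforward} otherwise.

If $|I|=2$, the monomials of the form $z_{I^c}P$ come from the term
$\mu_Iz_{I^c}$ of $u$ and the $R^+$-component of $\omega$. This gives (1). If
$I=\{i\}$, the only monomial that contributes is $\lambda_i^2z_{I^c}$. It
arises as the product of $u_{ij}\lambda_iz_{\{i,j\}^c}$ and $\lambda_iz_j$ with
$j\ne i$, which gives (2).
\end{proof}

\subsection{The choice of a direction}
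Let $H:=\bigoplus_{|I|=2}H_I$, a real vector space of dimension $30$. For $u$
as in \eqref{eq:u}, let
\[
\Theta_u\colon H\longrightarrow(R^+)^*,\qquad\Theta_u(\eta):=D(\eta,(0,u)).
\]
For $I=\{i,j\}$ with $i<j$, define a real linear map
$\beta_I\colon H_I\to\C$ by $\beta_I(\eta):=\Theta_u(\eta)(\lambda_ix_i)$. We
have $\lambda_ix_i+\lambda_jx_j=0$ in $R_I^{(1)}$. So for $\eta\in H_I$,
\begin{equation}\label{eq:beta}
\Theta_u(\eta)|_N=\beta_I(\eta)\,\theta_I,
\end{equation}
where $\theta_I\in N^*$ is $1$ on $\lambda_ix_i$, is $-1$ on $\lambda_jx_j$,
and is $0$ on the other two generators. It is convenient to view the sets $I$
as the edges of the complete graph on $\{0,1,2,3\}$.

\begin{lemma}\label{lem:general}
There is a $u$ of the form \eqref{eq:u} with the following properties.
\begin{enumerate}
\item The map $\Theta_u$ is an isomorphism of real vector spaces.
\item Each $\beta_I$ is surjective.
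\item We have $D(\eta_0+\dots+\eta_3,(0,u))=\sum_{p\in\calP}d_p\chi_p$ with all
$d_p\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each property fails on a real algebraic subset of $\C^{12}$. It is enough to
show that each of these subsets is proper.

(1) Take $\mu_I=t_I\lambda_{\min I}$ with $t_I\in\C$. Let $A_I$ be the complex
$15\times5$ matrix of $\Theta_u|_{H_I}$ for $t_I=1$, with respect to a real
basis of $H_I$. By Lemma~\ref{lem:Deta}, its columns are a basis of the space
of functionals on $U^4/U$ that factor through $v_i-v_j$. It follows that if
three edges $I$ form a spanning tree, then the three $A_I$ together form an
invertible matrix. Now $\Theta_u$ is an isomorphism if and only if the
$30\times30$ matrix with the six column blocks
\[
\begin{pmatrix}t_IA_I\\ \overline{t_I}\,\overline{A_I}\end{pmatrix}
\]
is invertible. Its determinant is a polynomial in the $t_I$ and
$\overline{t_I}$, and to show that it is not identically zero we may treat
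these as independent variables. Substitute $(1,0)$ for $(t_I,\overline{t_I})$
on the edges $01,12,23$, and $(0,1)$ on the edges $02,03,13$. Both triples are
spanning trees, so the resulting matrix is block diagonal and invertible.

(2) In $R_I^{(2)}$ we have
\[
\mu_I\cdot\lambda_ix_i=\lambda_i\lambda_j\,(u_{ji}x_i-u_{ij}x_j).
\]
Multiplication by $\lambda_i\lambda_j$ is injective on $U^*$. So, as $\mu_I$
varies, $\beta_I$ runs through a two-dimensional complex subspace of
$\operatorname{Hom}_\R(H_I,\C)$. A functional fails to be surjective only if it
is a complex multiple of a real valued one. This cannot hold throughout the
subspace, because $\PP^4(\R)$ contains no complex line.

(3) By Lemma~\ref{lem:Deta}, the map
$u\mapsto D(\eta_0+\dots+\eta_3,(0,u))$ is an isomorphism
$\C^{12}\to(R^-)^*$. The $\chi_p$ are a basis of the target, by
Lemma~\ref{lem:independent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:differential}]
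Fix $u$ as in Lemma~\ref{lem:general}, and let $H'\subset H$ be the real
subspace of those $\eta$ for which $\Theta_u(\eta)$ vanishes on $N$. By
Lemmas~\ref{lem:independent} and~\ref{lem:general}(1), the formula
\[
\Theta_u(\eta)=\sum_{p\in\calP}c_p\psi_p
\]
defines an isomorphism $\eta\mapsto(c_p)$ from $H'$ onto $\C^{12}$. Each edge
$I$ lies in a triangle, and the three $\theta_I$ of a triangle satisfy a linear
relation with nonzero coefficients. By \eqref{eq:beta} and
Lemma~\ref{lem:general}(2), none of the functions
$\eta=(\eta_I)\mapsto\beta_I(\eta_I)$ vanishes identically on $H'$. Avoiding
finitely many proper subspaces of $H'$, we can therefore choose $\eta\in H'$
such that
\[
\beta_I(\eta_I)\ne0\ \text{ for all }I,\qquad
c_p/d_p\notin\R\ \text{ for all }p\in\calP.
\]
Put
\[
\gamma_1:=\eta+\sum_{i=0}^3\eta_i+\sum_\nu\delta_\nu,\qquad
s_{p^\pm}:=-\frac{c_p\pm d_p}{2\kappa_{p^\pm}},\qquad w_1:=(s,u).
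\]
No $s_\nu$ is zero. By \eqref{eq:Ddelta},
\[
D(\gamma_1,w_1)=\sum_{p\in\calP}\Big(c_p\psi_p+d_p\chi_p
-\frac{c_p+d_p}2(\psi_p+\chi_p)-\frac{c_p-d_p}2(\psi_p-\chi_p)\Big)=0,
\]
which is (1).

The coordinate direction $s_\nu$ is sent by $D(\gamma_1,\,\cdot\,)$ to
$\kappa_\nu\varphi_\nu$. So the image of this map contains the annihilator of
$N$, by Lemma~\ref{lem:independent}. The vector $(0,\mu_Iz_{I^c})$ is sent to a
functional whose restriction to $N$ is $\beta_I(\eta_I)\theta_I$. The
$\theta_I$ span $N^*$, so (2) follows.

The image of $D(\,\cdot\,,w_1)$ contains $\Theta_u(H)=(R^+)^*$. Modulo this
subspace, the images of $\delta_{p^+}$ and $\delta_{p^-}$ are
$-\frac12(c_p+d_p)\chi_p$ and $\frac12(c_p-d_p)\chi_p$. Since
$c_p/d_p\notin\R$, they span $\C\chi_p$ over $\R$. The $\chi_p$ are a basis of
$(R^-)^*$, so (3) follows.
\end{proof}

\section{Smooth fourfolds violating the integral Hodge conjecture}
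\label{sec:Density}

\begin{proof}[Proof of Theorem I]
Use the coordinates on $\Bt$ to identify it with a neighborhood of $0$ in $T$.
For $\gamma\in L_0\otimes\R$, $w\in T$ near $w_1$, and $t\in\C$ near $0$, set
\[
G(\gamma,t,w):=t^{-1}\,\Pi_\gamma(tw)\in R^*.
\]
By Proposition~\ref{prop:periods}, this function is real linear in $\gamma$ and
holomorphic in $(t,w)$, and $G(\gamma,0,w)=D(\gamma,w)$. Let $M$ be its zero
set near the point $(\gamma_1,0,w_1)$, which lies on $M$ by
Theorem~\ref{thm:differential}(1).

By Theorem~\ref{thm:differential}(2), we can write $T=T'\oplus T''$ so that
$D(\gamma_1,\,\cdot\,)$ is an isomorphism on $T''$. The implicit function
theorem then describes $M$ as a graph
\[
w''=h(\gamma,t,w'),\qquad\gamma\in\calU,\quad(t,w')\in Z.
\]
Here $\calU$ is a neighborhood of $\gamma_1$ in $L_0\otimes\R$, $Z$ is a
polydisc centered at $(0,w_1')$, and $h$ is real analytic, and holomorphic in
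$(t,w')$. For $\gamma\in\calU$, define
\[
g_\gamma\colon Z\longrightarrow\Bt,\qquad
g_\gamma(t,w'):=t\cdot\big(w'+h(\gamma,t,w')\big).
\]
This map is holomorphic, its image contains $0$, and
$\Pi_\gamma\circ g_\gamma=0$. Let $Z^*\subset Z$ be the set on which $t\ne0$.
The coordinates $s_\nu$ of $w_1$ are nonzero, so after shrinking $\calU$ and
$Z$ we have $g_\gamma(Z^*)\subset\Bt^\circ$.

By Theorem~\ref{thm:differential}(3), the derivative of $G$ with respect to
$\gamma$ is surjective at $(\gamma_1,0,w_1)$. After shrinking again, the
projection $(\gamma,t,w)\mapsto(t,w)$ is therefore a submersion on $M$. The map
$(t,w)\mapsto tw$ is a submersion where $t\ne0$, and $\Bt^\circ\to B$ is a
local isomorphism. Hence the map
\[
\Phi\colon\calU\times Z^*\longrightarrow B
\]
that sends $(\gamma,z)$ to the image of $g_\gamma(z)$ is open.

Since $2\gamma_0\in L_0$, the union of the sets $n^{-1}(\gamma_0+L_0)$ for
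$n\ge1$ is a dense subset of $L_0\otimes\R$. Suppose that $\gamma\in\calU$ and
that $n\gamma$ is a candidate class. Then $\Pi_{n\gamma}\circ g_\gamma=0$, so
Proposition~\ref{prop:specialization} shows that $\Phi(\gamma,z)\in\calN$ for a
dense set of $z\in Z^*$. Thus $\Phi^{-1}(\calN)$ is dense in
$\calU\times Z^*$, and the closure of $\calN$ contains the nonempty open set
$\Phi(\calU\times Z^*)$.
\end{proof}

\begin{remark}
Letting $t$ tend to $0$ in the proof shows that the nodal fourfold $V$ lies in
the closure of the open set that we have constructed. In particular, $V$ is a
limit of smooth counterexamples.
\end{remark}

\end{document}
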